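\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wtil}[1]{\widetilde{#1}}
\newcommand{\cyc}{\mathrm{cyc}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
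\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\title[Ubiquity of pseudo-null Iwasawa modules]
{Ubiquity of pseudo-null Iwasawa modules for $p$-extensions with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Iwasawa theory, Greenberg's generalized conjecture, fine Selmer groups, restricted ramification}
\subjclass[2020]{11R23, 11R34}

\begin{document}

\begin{abstract}
Let $F$ be a number field containing the $2p$-th roots of unity.
We prove Greenberg's generalized conjecture for all sufficiently large finite $p$-extensions of $F$ unramified outside $p$, together with its analogue for fine Selmer groups.
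We also show that the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $p$ has an open subgroup that is free-by-$\Z_p$.
These results need no hypothesis on class groups, $\mu$-invariants, or Leopoldt's conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a prime number $p$.
For an algebraic extension $L$ of $\Q$, let $X(L)$ be the Galois group of its maximal unramified abelian pro-$p$ extension.
For a number field $E$, let $\wtil{E}$ be the compositum of its $\Z_p$-extensions.
Greenberg's generalized conjecture \cite[Conjecture 3.5]{Gre01} predicts that $X(\wtil{E})$ is pseudo-null.
It has been verified for imaginary quadratic fields of class number prime to $p$ (Minardi \cite{Min86}), for $\Q(\mu_p)$ with $p < 1000$ (Sharifi \cite{Sha08}, building on McCallum--Sharifi \cite{MS03}), and for several other families (e.g., \cite{Fuj17}, \cite{Ngu25}, \cite{Yan26}).
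All of these results rest on special properties of the field or on numerical computation.

For general $p$-adic Lie extensions, Hachimori--Sharifi \cite{HS05} found that pseudo-nullity can fail.
Kataoka \cite{Kat24} then determined exactly when it holds for the minus components over CM-fields, and it turned out to hold only in very special situations.

We show that the picture is reversed outside the world of CM-fields.
For any fixed set of ramified primes, {\it every} sufficiently large $p$-adic Lie extension has a pseudo-null unramified Iwasawa module (Theorem \ref{thm:main}).
This includes Greenberg's generalized conjecture for all sufficiently large number fields in the maximal $p$-ramified pro-$p$ extension.

\subsection{Main theorems for unramified Iwasawa modules}\label{ss:intro_X}

The following setting is used throughout; $p = 2$ is allowed.
\begin{itemize}
\item
$F$ is a number field that contains the group $\mu_{2p}$ of $2p$-th roots of unity.
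\item
$S$ is a finite set of finite primes of $F$ that contains the set $S_p$ of $p$-adic primes.
The case $S = S_p$ is of particular interest.
\item
$F_S$ is the maximal pro-$p$ extension of $F$ unramified outside $S$, and $G = \Gal(F_S/F)$.
\end{itemize}

\begin{thm}\label{thm:main}
There is a finite Galois extension $F'$ of $F$ in $F_S$ with the following property.
Let $E$ be a number field with $F' \subset E \subset F_S$, and let $L/E$ be a $p$-adic Lie extension with $\wtil{F'} \subset L \subset F_S$.
Then $X(L)$ is pseudo-null over $\Z_p[[\Gal(L/E)]]$.

In particular, Greenberg's generalized conjecture is true for every number field $E$ with $F' \subset E \subset F_S$.
\end{thm}

\begin{eg}
Let $k$ be an arbitrary number field.
Put $E_0 = k(\mu_{2p})$, and let $E_{i+1}$ be the maximal abelian extension of $E_i$ of exponent $p$ unramified outside $p$.
Then Greenberg's generalized conjecture is true for all but finitely many of the fields $E_i$.
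\end{eg}

By a {\it tower} we mean an increasing sequence of finite Galois extensions of $F$ whose union is $F_S$.
The proof of Theorem \ref{thm:main} also gives the following.

\begin{thm}\label{thm:tower}
For any tower $\{E_i\}_i$, the following hold.
\begin{itemize}
\item[(1)]
The $p$-rank of the class group of $E_i$ and the Leopoldt defect of $E_i$ are $o([E_i:\Q])$.
\item[(2)]
Let $d \geq 1$.
For all large $i$, there is a $\Z_p^d$-extension $N/E_i$ such that $X(N)$ is finitely generated over $\Z_p$.
\item[(3)]
For all large $i$, there is a $\Z_p$-extension $N/E_i$ such that $\Gal(F_S/N)$ is a free pro-$p$ group.
\end{itemize}
\end{thm}

Let $F^{\cyc}$ be the cyclotomic $\Z_p$-extension of $F$.
Iwasawa's $\mu = 0$ conjecture for $F$ is equivalent to the freeness of $\Gal(F_S/F^{\cyc})$ (see \cite[Chap.~XI, \S 3]{NSW08}).
Thus (3) says that an open subgroup of $G$ always has the structure that this conjecture predicts.
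It may be viewed as an arithmetic counterpart of the virtual fibering theorems of Agol \cite{Ago13} and Kielak \cite{Kie20}.

\subsection{Main theorems for fine Selmer groups}\label{ss:intro_Y}

Let $D$ be a discrete $G$-module that is isomorphic to $(\Q_p/\Z_p)^g$ as a group.
For instance, $D$ may be the $p$-power torsion of an abelian variety over $F$ with rational $p$-torsion and with good reduction outside $S$.
For $F \subset L \subset F_S$, let $Y(D/L)$ be the Pontryagin dual of the fine Selmer group
\[
\Ker \Big( H^1(F_S/L, D) \to \prod_{w \mid S} H^1(L_w, D) \Big).
\]
For elliptic curves, its pseudo-nullity is the subject of Conjecture B of Coates--Sujatha \cite{CS05}.

\begin{thm}\label{thm:fine}
The field $F'$ in Theorem \ref{thm:main} can be chosen so that $Y(D/L)$ is pseudo-null over $\Z_p[[\Gal(L/E)]]$ for every $L/E$ as in that theorem and every $D$.
\end{thm}

Following \cite{HS05}, call a $p$-adic Lie extension $L/F$ in $F_S$ {\it strongly admissible} if $L \supset F^{\cyc}$ and $\Gal(L/F)$ is torsion-free of dimension at least $2$.
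When $\mu = 0$, it is enough for such an $L$ to contain a fixed {\it finite} extension.

\begin{thm}\label{thm:adm}
Suppose that the $\mu$-invariant of $X(F^{\cyc})$ is zero, and let $g \geq 1$.
Then there is a finite extension $F''$ of $F$ in $F_S$ with the following property.
For every strongly admissible $L/F$ with $F'' \subset L \subset F_S$ and every $D$ of corank $g$, both $X(L)$ and $Y(D/L)$ are pseudo-null.
\end{thm}

The hypothesis holds if $F/\Q$ is abelian, by Ferrero--Washington \cite{FW79}.

\subsection{The idea of the proof}\label{ss:outline}

Since $S$ is fixed, we cannot introduce auxiliary primes to adjust the arithmetic.
Everything has to be extracted from the given group $G$.

For a number field $E \subset F_S$, consider the image $\cL$ of $H^1(F_S/E, \F_p)$ in $\bigoplus_{w \mid p} H^1(E_w, \F_p)$.
Our key result (Theorem \ref{thm:key}) says that, for any nontrivial partition of the $p$-adic primes into two parts, $\cL$ is eventually very far from being the direct sum of its two projections.
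If it were close to the direct sum, the generalized principal ideal theorem of Eisenbud--Evans would produce many $\Z_p$-extensions that are ramified only in one part.
This conflicts with Waldschmidt's theorem on $p$-adic logarithms.

On the other hand, as in McCallum--Sharifi \cite{MS03}, pseudo-nullity follows from the non-degeneracy of a cup product.
We show that a degenerate generic cup product over $E$ forces an almost degenerate class that is defined over $F$ (Proposition \ref{prop:generic}).
There are only finitely many classes over $F$.
Each of them gives a partition of the $p$-adic primes high in the tower, so the key result excludes them all.

\begin{rem}
We do not prove Greenberg's generalized conjecture for $F$ itself, and we give no bound for $[F':F]$.
The $\Z_p$-extension in Theorem \ref{thm:tower}(3) is not claimed to be the cyclotomic one.
\end{rem}

\section{Preliminaries}\label{sec:pre}

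\subsection{Modules over Iwasawa algebras}

Let $\cG$ be a pro-$p$, $p$-adic Lie group.
The ring $\Lambda = \Z_p[[\cG]]$ is noetherian, and it is a domain when $\cG$ is torsion-free.
A finitely generated $\Lambda$-module $M$ is called pseudo-null if $\Ext_{\Lambda}^i(M, \Lambda) = 0$ for $i = 0, 1$.
This notion is unchanged when $\cG$ is replaced by an open subgroup.
See \cite{Ven02} and \cite[\S 3]{HS05}.

\begin{lem}\label{lem:PN}
Let $\cH$ be a closed normal subgroup of $\cG$, and let $M$ be a $\Lambda$-module that is finitely generated over $\Z_p[[\cH]]$.
\begin{itemize}
\item[(1)]
If $\cG/\cH \simeq \Z_p$ and $M$ is torsion over $\Z_p[[\cH]]$, then $M$ is pseudo-null.
\item[(2)]
If $\cG/\cH \simeq \Z_p^2$, then $M$ is pseudo-null.
\end{itemize}
\end{lem}

\begin{proof}
Claim (1) is \cite[Lemma 3.1]{HS05}.
For (2), we may assume that $\cG$ is torsion-free.
Take $\cH \subset \cH_1 \subset \cG$ with $\cG/\cH_1 \simeq \Z_p$.
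The domain $\Z_p[[\cH_1]]$ is not finitely generated over $\Z_p[[\cH]]$, so it does not embed in $M$.
Hence $M$ is torsion over $\Z_p[[\cH_1]]$, and (1) applies.
\end{proof}

\begin{lem}\label{lem:slice}
Let $H \simeq \Z_p^m$ and $0 \leq e \leq m$.
Let $M$ be a finitely generated $\F_p[[H]]$-module of Krull dimension at most $e$.
Then $M_{H_0}$ is finite for some direct summand $H_0 \subset H$ of rank $e$.
\end{lem}

\begin{proof}
We may assume $e \geq 1$.
If $\fp$ is a non-maximal prime of $\F_p[[H]]$, the closed subgroup $\{\sigma \in H \mid \sigma - 1 \in \fp\}$ has infinite index, since $\F_p[[H]]/\fp$ is infinite.
So we can find $\sigma \in H \setminus H^p$ such that $\sigma - 1$ lies in none of the non-maximal minimal primes of the support of $M$.
Then $M/(\sigma - 1)M$ has dimension at most $e-1$, and we conclude by induction.
\end{proof}

\subsection{Growth of invariants}

The next lemma is a form of the well-known monotonicity of mod $p$ Betti numbers in $p$-power coverings (cf.~\cite{BLLS14}).

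\begin{lem}\label{lem:growth}
Let $G_0$ be a pro-$p$ group and $\cD$ a discrete $\F_p[G_0]$-module such that $\cD^{G_0}$ is finite.
\begin{itemize}
\item[(1)]
If $U \subset G_0$ is a closed subgroup and $U'$ is open in $U$, then $\dim \cD^{U'} \leq [U:U'] \dim \cD^U$.
\item[(2)]
There are real numbers $\varepsilon(V) \geq 0$, indexed by the open subgroups $V$ of $G_0$, with the following properties.
The ratio $\varepsilon(V)/[G_0:V]$ tends to $0$ as $V$ shrinks to $\{1\}$.
For any field $\K$ of characteristic $p$ and any finite-dimensional $\K$-representation $B$ of $V$ with open kernel, we have
\[
\dim_{\K} (\cD \otimes_{\F_p} B)^V \geq \big(\dim \cD^V - \varepsilon(V)\big) \dim_{\K} B.
\]
\end{itemize}
\end{lem}

\begin{proof}
(1)
We have $\cD^{U'} = \Hom_U(\F_p[U/U'], \cD)$, and all composition factors of $\F_p[U/U']$ are trivial.
This argument also works for modules over $\K$.

(2)
Put $\beta = \inf_V \dim \cD^V/[G_0:V]$ and $\varepsilon(V) = \dim \cD^V - \beta [G_0:V]$.
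The first property follows from (1).
If $V'$ is the kernel of $B$, then (1) for $\cD \otimes B$ gives
\[
[V:V'] \dim_{\K} (\cD \otimes B)^V \geq \dim \cD^{V'} \cdot \dim_{\K} B \geq \beta [G_0:V'] \dim_{\K} B,
\]
which is the second property.
\end{proof}

\subsection{Two theorems on ranks of matrices}

\begin{thm}[Eisenbud--Evans \cite{EE76}, Bruns \cite{Bru81}]\label{thm:EE}
Let $(R, \fm)$ be a noetherian local domain, $M$ a finitely generated $R$-module, and $x \in \fm M$.
Then the ideal $\{\phi(x) \mid \phi \in \Hom_R(M, R)\}$ has height at most $\rank_R M$.
\end{thm}

We will take $M$ to be the column module of a matrix $J$ over $R$.
The theorem then shows that, for a column vector $t$ with entries in $\fm$, the entries of $Jt$ generate an ideal of height at most $\rank J$.

Let $\mathbb{L} \subset \C_p$ be the $\Q$-vector space spanned by the $p$-adic logarithms of algebraic units.

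\begin{thm}[{Waldschmidt \cite[Th\'eor\`eme 2.1.p]{Wal81}}]\label{thm:W}
Suppose that an $m \times l$ matrix with entries in $\mathbb{L}$ has rank less than $ml/(m+l)$.
Then, after multiplication by suitable invertible rational matrices on both sides, it has a zero block of size $m' \times l'$ with $m'/m + l'/l > 1$.
\end{thm}

This is the formulation of Dasgupta \cite[Theorem 1.6]{Das23}, who also gives a proof in the $p$-adic case.
We need the following standard consequence (cf.~Roy \cite[Corollary 1]{Roy92}).

\begin{cor}\label{cor:W}
Let $\cX \times \cZ \to \mathbb{L}$ be a bilinear pairing of finite-dimensional $\Q$-vector spaces.
For a subspace $\cX' \subset \cX$, let $c(\cX')$ be the codimension of $\cX'^{\perp}$ in $\cZ$.
Let $\theta > 0$, and suppose that $c(\cX') \geq \theta \dim \cX'$ for all $\cX'$.
Then the matrix of the pairing has rank at least $\frac{\theta}{1+\theta} \dim \cX$ over $\C_p$.
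\end{cor}

\begin{proof}
We use induction on $\dim \cX$.
Choose $\cX_1 \neq 0$ for which $\theta_1 = c(\cX_1)/\dim \cX_1$ is minimal, and put $m = \dim \cX_1$ and $l = c(\cX_1)$.
A zero block as in Theorem \ref{thm:W} for the pairing on $\cX_1 \times \cZ/\cX_1^{\perp}$ would give an $m'$-dimensional subspace $\cX'$ with $c(\cX') \leq l - l' < \theta_1 m'$.
So this pairing has rank at least $ml/(m+l) \geq \theta m/(1+\theta)$.

The pairing on $\cX/\cX_1 \times \cX_1^{\perp}$ satisfies the hypothesis again, because $c(\cX') - c(\cX_1) \geq \theta_1 \dim (\cX'/\cX_1)$ for $\cX' \supset \cX_1$.
The original matrix is block triangular with these two diagonal blocks, so the claim follows.
\end{proof}

\section{Results for finite layers}\label{sec:finite}

In this section we prove the key result, Theorem \ref{thm:key}.
Cohomology groups have coefficients in $\F_p$ unless otherwise indicated.
We recall that $G$ is finitely presented and has cohomological dimension at most $2$ (see \cite[Chaps.~VIII and X]{NSW08}).

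\subsection{Statement of the key result}\label{ss:key}

Let $\Omega$ be the profinite set of $p$-adic primes of $F_S$.
Let $T \subset \Omega$ be a non-empty clopen subset and $G_T \subset G$ its stabilizer, which is open.
Write $C(T)$ for the ring of locally constant functions $T \to \F_p$, and put
\[
\cC_T = C(T)/\{\text{constants}\}, \qquad \cC = \cC_{\Omega}.
\]
Then $\cC_T$ is a discrete $G_T$-module.
For a closed subgroup $U \subset G_T$, we have an exact sequence
\begin{equation}\label{eq:seq}
0 \to \F_p \to C(T)^U \to \cC_T^U \to H^1(U) \to H^1(U, C(T)) \to H^1(U, \cC_T).
\end{equation}

Let $V \subset G_T$ be an open subgroup.
We attach the following objects to $V$.
\begin{itemize}
\item
$E$ is the fixed field of $V$, $n = [E:\Q]$, and $s$ is the number of primes of $E$ above $S$.
We regard $V \backslash T$ as a set of $p$-adic primes of $E$.
\item
$H = \Gal(\wtil{E}/E)$.
This is a quotient of $V$, and $\rank_{\Z_p} H \geq n/2 + 1$.
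\item
$\cU_T = \bigoplus_{w \in V \backslash T} H^1(E_w)$, which is a direct summand of $\cU = \cU_{\Omega}$.
\item
$\cL_T$ is the image of $H^1(V)$ in $\cU_T$, and $\cL = \cL_{\Omega}$.
\end{itemize}
The number
\[
\nu(T) = \frac{1}{n} \sum_{w \in V \backslash T} [E_w:\Q_p]
\]
is positive, independent of $V$, and additive in $T$, and we have $\nu(\Omega) = 1$.

By Shapiro's lemma, $H^1(V, C(T))$ is the sum of the groups $H^1(V_w)$ over $w \in V \backslash T$, where $V_w$ is a decomposition group.
It therefore embeds in $\cU_T$, and \eqref{eq:seq} gives
\begin{equation}\label{eq:dim}
\dim \cC_T^V = \# (V \backslash T) - 1 + \dim H^1(V) - \dim \cL_T.
\end{equation}
In particular, Lemma \ref{lem:growth} applies to $G_T$ and $\cC_T$.
We write $\varepsilon_T(V)$ for the resulting numbers.

In asymptotic statements, $E$ runs over a tower, and we ignore finitely many of its members.
We have $\varepsilon_T(V) = o(n)$.
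We also have $s = o(n)$, since every finite prime has an infinite decomposition group in $F^{\cyc}/F$.

\begin{lem}\label{lem:recip}
For any open subgroup $V \subset G_T$, we have $\dim (\cL \cap \cU_T) \leq \nu(T) n/2 + 3s$.
\end{lem}

\begin{proof}
Since $\mu_p \subset E$, the dimension of $H^1(E_w)$ is $[E_w:\Q_p] + 2$ for $w \mid p$ and is $2$ for the other finite primes.
The Hilbert symbols define a perfect pairing on $\cU_T$.
Let $\cL' \subset \cL$ be the image of the classes that are locally trivial above $S \setminus S_p$.
Its codimension is at most $2s$.
As $E$ has no real places, the reciprocity law shows that $\cL' \cap \cU_T$ is totally isotropic.
Its dimension is thus at most $\frac{1}{2} \dim \cU_T \leq \nu(T) n/2 + s$.
\end{proof}

\begin{defn}
A function $f \in C(\Omega)$ that is fixed by $V$ acts on $\cU$, multiplying the $w$-component by $f(w)$.
We put
\[
\rho_V(f) = \dim \, (f \cL + \cL)/\cL.
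\]
\end{defn}

Equivalently, $\rho_V(f)$ is the codimension of $\{x \in \cL \mid fx \in \cL\}$ in $\cL$.
It follows that
\begin{equation}\label{eq:subadd}
\rho_V(f + f') \leq \rho_V(f) + \rho_V(f'),
\qquad
\rho_V(f f') \leq \rho_V(f) + \rho_V(f').
\end{equation}
For the characteristic function $\one_T$, we have $\one_T \cL = \cL_T$ and $\cL_T \cap \cL = \cU_T \cap \cL$.
So Lemma \ref{lem:recip} implies
\begin{equation}\label{eq:LT}
\dim \cL_T \leq \rho_V(\one_T) + \nu(T) n/2 + 3s.
\end{equation}

\begin{thm}\label{thm:key}
Let $f \in C(\Omega)$ be non-constant.
Then $\liminf \rho_V(f)/n > 0$ along any tower.
\end{thm}

The proof is given in \S \ref{ss:pf_key}, after three propositions.

\subsection{$\Z_p$-extensions with few ramified primes}\label{ss:trans}

For a non-empty clopen subset $\Sigma \subset \Omega$, let $z_{\Sigma}(V)$ be the $\Z_p$-rank of the Galois group of the maximal abelian pro-$p$ extension of $E$ unramified outside $V \backslash \Sigma$.
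We bound it by combining transcendence with the Galois structure of units, as is customary in the study of Leopoldt's conjecture (see \cite{Wal81}, \cite{Mak22}).

\begin{prop}\label{prop:trans}
Put $t = \nu(\Sigma)$.
Then
\[
z_{\Sigma}(V) \leq \frac{2t^2}{1+2t} \, n + o(n).
\]
\end{prop}

\begin{proof}
Fix embeddings of $\overline{\Q}$ into $\C$ and $\C_p$, and let $\iota$ be the complex conjugation.
Let $I$ be the set of embeddings $E \to \overline{\Q}$.
Let $I_{\Sigma} \subset I$ consist of those that induce a prime in $V \backslash \Sigma$, so $\# I_{\Sigma} = tn$.
Consider the pairing
\[
\Q^I \times (\mathcal{O}_E^{\times} \otimes \Q) \to \mathbb{L},
\qquad
\langle x, u \rangle = \sum_{\sigma \in I} x_{\sigma} \log_p \sigma(u).
\]
By class field theory, $z_{\Sigma}(V) = tn - r$, where $r$ is the $\C_p$-rank of its restriction to $\Q^{I_{\Sigma}}$.
We shall apply Corollary \ref{cor:W} to a large subspace $\cX$ of $\Q^{I_{\Sigma}}$.

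{\it Step 1: the choice of $\cX$.}
Let $\Delta$ be the Galois group of the normal closure of $E/\Q$.
It acts transitively on $I$.
Let $\Theta$ be the average of the $\Delta$-conjugates of $\iota$, acting on $\Q^I$.
This operator is symmetric and commutes with $\Delta$.
Its eigenvalues have the form $\chi(\iota)/\chi(1)$ for irreducible characters $\chi$, so they are rational.

We claim that $\tr(\Theta^2) = o(n)$.
Let $k \subset E$ be Galois over $\Q$, and let $\kappa$ be the number of conjugates of $\iota$ in $\Gal(k/\Q)$.
The trace of $\Theta^2$ is the average, over pairs of conjugates $\iota', \iota''$ of $\iota$, of the number of fixed points of $\iota' \iota''$ on $I$.
A fixed point can exist only if $\iota'$ and $\iota''$ agree on $k$.
Hence $\tr(\Theta^2) \leq n/\kappa$.
Now put $k_0 = \Q(\mu_{2p})$.
The field $\wtil{k_0} \subset F_S$ is Galois over $\Q$, and the minus part of $\Gal(\wtil{k_0}/k_0)$ has rank $[k_0:\Q]/2 > 0$.
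So $\iota$ has infinitely many conjugates in $\Gal(\wtil{k_0}/\Q)$.
Therefore $\kappa$ can be made arbitrarily large along the tower, which proves the claim.

Fix $0 < \eta < 1$.
Let $\cX_{\eta} \subset \Q^I$ be the sum of the eigenspaces of $\Theta$ with eigenvalues in $[-\eta, \eta]$.
It is $\Delta$-stable and contains no nonzero constant vector.
Its codimension is at most $\tr(\Theta^2)/\eta^2 = o(n)$.
Thus $\cX = \cX_{\eta} \cap \Q^{I_{\Sigma}}$ has dimension at least $tn - o(n)$.

{\it Step 2: the hypothesis of Corollary \ref{cor:W}.}
Let $\cX' \subset \cX$ be a subspace, and let $\cY \subset \cX_{\eta}$ be the $\Q[\Delta]$-module that it generates.
Let $\Pi$ and $\Pi_{\Sigma}$ be the orthogonal projections of $\Q^I$ onto $\cY$ and $\Q^{I_{\Sigma}}$.
Since $\Pi$ commutes with the transitive group $\Delta$, all its diagonal entries equal $\dim \cY/n$.
The operator $\Pi_{\Sigma} \Pi \Pi_{\Sigma}$ is positive semi-definite and is the identity on $\cX'$.
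Taking its trace, we obtain
\begin{equation}\label{eq:uncertainty}
\dim \cX' \leq t \dim \cY.
\end{equation}

We have $\langle x, u \rangle = 0$ if and only if $\prod_{\sigma} \sigma(u)^{x_{\sigma}}$ is trivial in $\overline{\Q}^{\times} \otimes \Q$.
This condition on $x$ is $\Delta$-invariant.
Hence every $u \in \cX'^{\perp}$ satisfies $\sum_{\sigma} x_{\sigma} \log |\sigma(u)| = 0$ for all $x \in \cY$.
By Dirichlet's unit theorem, the $\iota$-invariant vectors of $\R^I$ that annihilate all units under this archimedean pairing are the constant ones.
It follows that $c(\cX') \geq \dim \cY^{\iota = 1}$.
Since $\iota$ and $\Theta$ have the same trace on $\cY$, we get
\[
c(\cX') \geq \frac{\dim \cY + \tr(\Theta \mid \cY)}{2} \geq \frac{1 - \eta}{2} \dim \cY \geq \frac{1-\eta}{2t} \dim \cX',
\]
where the last inequality is \eqref{eq:uncertainty}.

Corollary \ref{cor:W} now gives $r \geq \frac{1-\eta}{1 - \eta + 2t} \, tn - o(n)$.
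As $\eta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{From $\F_p$-characters to $\Z_p$-extensions}\label{ss:lift}

Let $H_T \subset H$ be the closed subgroup generated by the decomposition groups of the primes in $V \backslash T$.
The corresponding subgroup of the maximal elementary abelian quotient of $V$ has dimension $\dim \cL_T$.
A priori this does not bound the rank of $H_T$, since elements of decomposition groups may become $p$-th powers in $H$.
The next proposition shows that it does so asymptotically.

\begin{prop}\label{prop:lift}
We have $\rank_{\Z_p} H_T \leq \dim \cL_T + \varepsilon_T(V)$.
\end{prop}

\begin{proof}
Put $R = \F_p[[H]]$ and $m = \dim H^1(V)$.
Take a surjection $\cF \to V$ from the free pro-$p$ group on $x_1, \dots, x_m$, and let $\chi: \cF \to H \subset R^{\times}$ be the induced map.
Let $\partial_i: \cF \to R$ be the continuous crossed homomorphism, for the action via $\chi$, such that $\partial_i(x_j) = \delta_{ij}$.
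For $y \in \cF$ we have
\begin{equation}\label{eq:Fox}
\chi(y) - 1 = \sum_{i=1}^m \partial_i(y) (\chi(x_i) - 1),
\end{equation}
because both sides are crossed homomorphisms and they agree on the generators.

Choose representatives $w_1, \dots, w_b \in T$ of $V \backslash T$.
Let $y_1, \dots, y_l \in \cF$ consist of normal generators of $\Ker(\cF \to V)$ and of lifts of generators of the decomposition groups $V_{w_1}, \dots, V_{w_b}$.
Consider the $l \times m$ matrix $J = (\partial_i(y_j))_{j, i}$.
The elements $\chi(y_j) - 1$ generate the kernel of $R \to \F_p[[H/H_T]]$, whose height is $\rank_{\Z_p} H_T$.
By \eqref{eq:Fox} and Theorem \ref{thm:EE}, we obtain
\[
\rank_{\Z_p} H_T \leq \rank J.
\]

It remains to bound $\rank J$.
Let $q$ be a power of $p$, and put $B = \F_p[H/H^q]$.
The kernel of $J: B^m \to B^l$ is the space of crossed homomorphisms $V \to B$ that vanish on all $V_{w_j}$.
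View $\cC_T \otimes B$ as the space of $B$-valued functions on $T$ modulo constants.
In $(\cC_T \otimes B)^V$, the classes of functions $f$ that vanish at $w_1, \dots, w_b$ form a subspace of codimension at most $(b-1) \dim B$.
For such an $f$, the map $\sigma \mapsto \sigma f - f \in B$ is a crossed homomorphism that vanishes on all $V_{w_j}$.
If it is zero, then $f$ is $V$-equivariant, so $f = 0$.
Thus Lemma \ref{lem:growth}(2) and \eqref{eq:dim} give
\[
\frac{\dim \Ker(J \mid B^m)}{\dim B}
\geq \dim \cC_T^V - \varepsilon_T(V) - (b-1)
= m - \dim \cL_T - \varepsilon_T(V).
\]
In other words, $\dim J(B^m) \leq (\dim \cL_T + \varepsilon_T(V)) \dim B$.

On the other hand, let $\delta \in R$ be a nonzero minor of $J$ of size $\rank J$.
By Cramer's rule, $\dim J(B^m) \geq \rank J \cdot \dim \delta B$.
Since $R/\delta R$ has smaller Krull dimension than $R$, we have $\dim \delta B/\dim B \to 1$ as $q \to \infty$.
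Hence $\rank J \leq \dim \cL_T + \varepsilon_T(V)$.
\end{proof}

\begin{cor}\label{cor:small}
If $\Sigma \subset \Omega$ is non-empty and clopen with $t = \nu(\Sigma) < 1/2$, then
\[
\liminf \frac{\rho_V(\one_{\Sigma})}{n} \geq \frac{t(1-2t)}{2(1+2t)} > 0.
\]
\end{cor}

\begin{proof}
Put $T = \Omega \setminus \Sigma$, so $\rho_V(\one_T) = \rho_V(\one_{\Sigma})$.
The extension of $E$ with group $H/H_T$ is unramified outside $V \backslash \Sigma$.
By Proposition \ref{prop:lift} and \eqref{eq:LT},
\[
z_{\Sigma}(V) \geq \frac{n}{2} - \dim \cL_T - o(n) \geq \frac{tn}{2} - \rho_V(\one_{\Sigma}) - o(n).
\]
Now compare this with Proposition \ref{prop:trans}.
\end{proof}

\subsection{Generic cup products}\label{ss:generic}

Suppose that $V \subset G_T$ is normal in $G$.
Put $W = \cC_T^V$ and consider the $G_T$-equivariant cup product
\[
H^1(V) \times W \to H^1(V, \cC_T).
\]
If $\varphi \in W$ is the class of a function $f \in C(T)^V$, then $a \cup \varphi$ is the image of $a \cup f \in H^1(V, C(T))$.
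So \eqref{eq:seq} shows
\begin{equation}\label{eq:cup}
\dim (H^1(V) \cup \varphi) = \dim \, (f \cL_T + \cL_T)/\cL_T.
\end{equation}
For $T = \Omega$, the right hand side is $\rho_V(f)$.

Let $A \subset H^1(V)$ be a $G_T$-stable subspace with basis $\{e_l\}_l$, and let $d \geq 1$.
Let $\K = \F_p(t_{il})$ be the field of rational functions on the affine space $A^d$.
We indicate scalar extension to $\K$ by a subscript.
The elements $a_i = \sum_l t_{il} e_l \in A_{\K}$ for $1 \leq i \leq d$ define a $\K$-linear map
\[
\Phi_{A, d}: W_{\K}^d \to H^1(V, \cC_T)_{\K},
\qquad
(\varphi_1, \dots, \varphi_d) \mapsto \sum_{i=1}^d a_i \cup \varphi_i.
\]

\begin{prop}\label{prop:generic}
The following hold.
\begin{itemize}
\item[(1)]
The rank of $\Phi_{A,d}$ is at most $2d \varepsilon_T(V)$.
\item[(2)]
If $\Phi_{A,d}$ is not injective, there is a nonzero $\varphi \in \cC_T^{G_T}$ such that $\dim (A \cup \varphi) \leq 2d \varepsilon_T(V)$.
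\end{itemize}
\end{prop}

The point of (2) is that $\varphi$ lies in a finite set that does not depend on $V$.
The proof combines a familiar argument on spaces of matrices of bounded rank (cf.~Flanders \cite{Fla62}) with the going-down method of Koll\'ar--Szab\'o \cite{KS00}.

\begin{proof}
(1)
The class $a_i$ defines an extension $0 \to \K \to B \to \K \to 0$ of representations of $V$.
Tensoring with $\cC_T$ and taking invariants, we see that $\dim_{\K} (\cC_T \otimes B)^V$ equals $2 \dim W$ minus the rank of $a_i \cup (-)$ on $W_{\K}$.
By Lemma \ref{lem:growth}(2), this rank is at most $2 \varepsilon_T(V)$.

(2)
Let $P \subset W_{\K}$ be the $\K$-span of the components of all elements of $\Ker \Phi_{A,d}$.
It is nonzero by assumption.
Applying $\partial/\partial t_{jl}$ to a relation $\sum_i a_i \cup \varphi_i = 0$, we get
\[
e_l \cup \varphi_j = - \sum_{i} a_i \cup \frac{\partial \varphi_i}{\partial t_{jl}} \in \Imag \Phi_{A,d}.
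\]
Hence $A_{\K} \cup P \subset \Imag \Phi_{A,d}$.
By (1), we obtain
\begin{equation}\label{eq:lowrank}
\dim_{\K} (A_{\K} \cup \varphi) \leq 2d \varepsilon_T(V)
\quad \text{for all } \varphi \in P.
\end{equation}

The finite $p$-group $\Delta = G_T/V$ acts on $A^d$, hence on $\K$, and semilinearly on all scalar extensions to $\K$.
The tautological elements $a_i$ are fixed by this action, so $P$ is $\Delta$-stable.

We now specialize $P$.
Choose a basis $u_1, \dots, u_m$ of the linear forms on $A^d$ such that each span $\langle u_1, \dots, u_j \rangle$ is $\Delta$-stable.
The localization $\mathcal{O}$ of $\F_p[u_1, \dots, u_m]$ at $(u_1)$ is a $\Delta$-stable discrete valuation ring of $\K$, with residue field $\K' = \F_p(u_2, \dots, u_m)$.
The module $P \cap (W \otimes \mathcal{O})$ is a direct summand of $W \otimes \mathcal{O}$.
Its reduction $P' \subset W_{\K'}$ is therefore a nonzero $\Delta$-stable subspace.
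It satisfies \eqref{eq:lowrank} over $\K'$, since this condition is the vanishing of certain minors and every element of $P'$ lifts to $P$.

Repeating this with $u_2, \dots, u_m$, we reach a nonzero $\Delta$-stable subspace of $W$ that satisfies \eqref{eq:lowrank} over $\F_p$.
As $\Delta$ is a $p$-group, it contains a nonzero element of $W^{\Delta} = \cC_T^{G_T}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}\label{ss:pf_key}

Suppose that the theorem fails for $f$.
After passing to a subsequence of the tower, we have $\rho_V(f) = o(n)$.
The characteristic functions of the level sets of $f$ are polynomials in $f$.
By \eqref{eq:subadd}, they satisfy the same estimate.
So Corollary \ref{cor:small} shows that every non-empty level set has $\nu \geq 1/2$.
As $f$ is non-constant, we obtain a clopen set $T$ with
\[
\nu(T) = 1/2, \qquad \rho_V(\one_T) = o(n).
\]
Corollary \ref{cor:small} does not cover this borderline case, so we shall split $T$ further.

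By \eqref{eq:LT}, we have $\dim \cL_T \leq n/4 + o(n)$.
Since $\dim H^1(V) > n/2$, formula \eqref{eq:dim} gives $\dim \cC_T^V \geq n/4 - o(n)$.
Apply Proposition \ref{prop:generic} to this $T$, with $A = H^1(V)$ and $d = 1$.
By (1), the map $\Phi_{A,1}$ is not injective for large $n$.
So (2) provides a nonzero element $\varphi$ of the finite set $\cC_T^{G_T}$.
Passing to a subsequence again, we may assume that $\varphi$ is independent of $V$.

Let $f' \in C(T)$ represent $\varphi$.
It is non-constant, and it is fixed by $V$ for large $n$.
By \eqref{eq:cup}, we have $\dim \, (f' \cL_T + \cL_T)/\cL_T = o(n)$.
Extend $f'$ to $\Omega$ by zero.
Then $f' \cL = f' \cL_T$, so
\[
\rho_V(f') \leq \dim \, (f' \cL_T + \cL_T)/\cL_T + \rho_V(\one_T) = o(n).
\]
Let $\Sigma$ be the level set of a nonzero value of $f'$.
Then $\rho_V(\one_{\Sigma}) = o(n)$ by \eqref{eq:subadd}.
But $\Sigma$ is a non-empty proper clopen subset of $T$, so $\nu(\Sigma) < 1/2$.
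This contradicts Corollary \ref{cor:small}.
\qed

\section{Results for Iwasawa modules}\label{sec:Iw}

From now on we take $T = \Omega$.
For any intermediate field $K$ of $F_S/F$, put
\[
h(K) = \dim \cC^{\Gal(F_S/K)} \in \Z_{\geq 0} \cup \{\infty\}.
\]
For a number field $E$, formula \eqref{eq:dim} and Lemma \ref{lem:recip} give
\begin{equation}\label{eq:H1}
\dim H^1(V) \leq n/2 + h(E) + 3s.
\end{equation}
In \S \ref{ss:Zpd} we construct $\Z_p^d$-extensions $N$ with $h(N) < \infty$.
The main theorems are deduced in \S \ref{ss:pf_main}.

\subsection{Construction of $\Z_p^d$-extensions}\label{ss:Zpd}

\begin{lem}\label{lem:inj}
Fix $d \geq 1$.
For each member of a tower, let $A \subset H^1(V)$ be a $G$-stable subspace, and suppose that its codimension is $o(n)$.
Then $\Phi_{A,d}$ is injective for all large $n$.
\end{lem}

\begin{proof}
Suppose not.
Since $\cC^G$ is finite, Proposition \ref{prop:generic}(2) gives a fixed nonzero $\varphi \in \cC^G$ such that $\dim (H^1(V) \cup \varphi) = o(n)$ along a subsequence.
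By \eqref{eq:cup}, this contradicts Theorem \ref{thm:key}.
\end{proof}

Let $M_E$ be the Pontryagin dual of $\cC^{\Gal(F_S/\wtil{E})}$.
It is a module over $R = \F_p[[H]]$, whose maximal ideal we denote by $\fm$.
The quotient $M_E/\fm M_E$ is dual to the finite group $W = \cC^V$, so $M_E$ is finitely generated.

\begin{thm}\label{thm:codim}
Along any tower, the following hold.
\begin{itemize}
\item[(1)]
We have $h(E) = o(n)$.
\item[(2)]
Fix $d \geq 1$.
For all large $n$, the Krull dimension of $M_E$ is at most $\rank_{\Z_p} H - d$, and there is a $\Z_p^d$-extension $N/E$ with $h(N) < \infty$.
\end{itemize}
\end{thm}

\begin{proof}
(1)
Apply Lemma \ref{lem:inj} with $A = H^1(V)$ and $d = 1$.
Then Proposition \ref{prop:generic}(1) shows $h(E) \leq 2 \varepsilon_{\Omega}(V) = o(n)$.

(2)
Put $A = \Hom(H, \F_p)$, which is a $G$-stable subspace of $H^1(V)$ of dimension greater than $n/2$.
By (1) and \eqref{eq:H1}, its codimension is $o(n)$.
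So for large $n$, we have $\dim A \geq d$ and $\Phi_{A,d}$ is injective.

Write $M = M_E$.
We have $\fm/\fm^2 = A^*$, so $\mathrm{gr} \, M = \bigoplus_j \fm^j M/\fm^{j+1} M$ is a graded module over the symmetric algebra of $A^*$.
It is generated by $\mathrm{gr}^0 M = W^*$.
The surjection $A^* \otimes W^* \to \mathrm{gr}^1 M$ identifies the dual of $\mathrm{gr}^1 M$ with a subspace
\[
Q \subset A \otimes W = \Hom(H, W).
\]
Explicitly, $Q$ consists of the homomorphisms $\sigma \mapsto (\sigma - 1) \psi$, where $\psi \in \cC^{\Gal(F_S/\wtil{E})}$ is killed by $\fm^2$.
These are coboundaries when regarded as cocycles with values in $\cC$.
Hence $Q$ lies in the kernel of the cup product $A \otimes W \to H^1(V, \cC)$.

Let $A_0 \subset A_{\K}$ be the $d$-dimensional space spanned by $a_1, \dots, a_d$.
The injectivity of $\Phi_{A,d}$ shows that $Q_{\K} \cap (A_0 \otimes_{\K} W_{\K}) = 0$.
This intersection is dual to the degree one part of
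\[
(\mathrm{gr} \, M)_{\K} \big/ A_0^{\perp} (\mathrm{gr} \, M)_{\K},
\]
where $A_0^{\perp} \subset A_{\K}^*$ is the annihilator of $A_0$.
This quotient is therefore concentrated in degree zero, and it is finite-dimensional.
Since $\dim A_0^{\perp} = \rank_{\Z_p} H - d$, we obtain the bound on the Krull dimension of $\mathrm{gr} \, M$, and hence on that of $M$.

Finally, Lemma \ref{lem:slice} gives $H_0 \subset H$ such that $H/H_0 \simeq \Z_p^d$ and $M_{H_0}$ is finite.
If $N$ is the fixed field of $H_0$, then $M_{H_0}$ is dual to $\cC^{\Gal(F_S/N)}$, so $h(N) < \infty$.
\end{proof}

The invariant $h$ controls the Iwasawa modules in the following way.

\begin{prop}\label{prop:control}
Let $F \subset K \subset L \subset F_S$.
Suppose that $h(K) < \infty$ and that $L/K$ is Galois with $p$-adic Lie group $\cH$ (possibly trivial).
Let $D$ be as in \S \ref{ss:intro_Y}, of corank $g$.
Then $X(L)$ and $Y(D/L)$ are finitely generated over $\Z_p[[\cH]]$.
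If $\cH$ is torsion-free, their ranks are at most $2h(K) + 1$ and $g h(K)$, respectively.
\end{prop}

\begin{proof}
Let $C(\Omega, D)$ be the module of locally constant functions $\Omega \to D$, and put $\cC(D) = C(\Omega, D)/D$.
Then $\cC(D)[p] \simeq \cC \otimes D[p]$ is a successive extension of $g$ copies of $\cC$.
Put $U = \Gal(F_S/L)$, and let $Z(D)$ be the dual of $\cC(D)^U$.
By Nakayama's lemma, $Z(D)$ is generated over $\Z_p[[\cH]]$ by at most $g h(K)$ elements.

Take a class in $H^1(U, D)$ that is locally trivial at all $p$-adic primes.
By the compactness of $\Omega$, it comes from a class with the same property over a number field in $L$.
By Shapiro's lemma it vanishes in $H^1(U, C(\Omega, D))$, so it lies in the image of $\cC(D)^U \to H^1(U, D)$.
Therefore $Y(D/L)$ is a subquotient of $Z(D)$, which proves the claims for $Y(D/L)$.

Let $X_0 \subset X(L)$ be the closed subgroup generated by the decomposition groups at the $p$-adic primes.
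The same argument shows that $X(L)/X_0$ is a subquotient of $Z(\Q_p/\Z_p)$.
By \eqref{eq:seq}, the field $K$ has at most $h(K) + 1$ primes above $p$.
Decomposition groups in $X(L)$ are pro-cyclic, so $X_0$ is generated over $\Z_p[[\cH]]$ by at most $h(K) + 1$ elements.
The claims for $X(L)$ follow.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:pf_main}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fine}]
By Theorem \ref{thm:codim}(2), there are a finite Galois extension $F'/F$ in $F_S$ and a $\Z_p^2$-extension $N/F'$ with $h(N) < \infty$.
Let $L/E$ be as in Theorem \ref{thm:main}.
Then $NE \subset L$, and $NE/E$ is a $\Z_p^2$-extension.
Since $NE/N$ is finite, Lemma \ref{lem:growth}(1) shows $h(NE) < \infty$.
By Proposition \ref{prop:control}, both $X(L)$ and $Y(D/L)$ are finitely generated over $\Z_p[[\Gal(L/NE)]]$.
So they are pseudo-null by Lemma \ref{lem:PN}(2).
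The last assertion of Theorem \ref{thm:main} is the case $L = \wtil{E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
(1)
Among the unramified classes in $H^1(V)$, those that are locally trivial above $p$ form a subspace of codimension at most $\#(V \backslash \Omega)$.
So by \eqref{eq:dim}, the $p$-rank of the class group of $E$ is at most $h(E) + 1$.
The Leopoldt defect is $\rank_{\Z_p} H - n/2 - 1$, which is at most $h(E) + 3s$ by \eqref{eq:H1}.
Both are $o(n)$ by Theorem \ref{thm:codim}(1).

(2)
Combine Theorem \ref{thm:codim}(2) with Proposition \ref{prop:control} for $K = L = N$.

(3)
For a prime $w$ of $E$ above $S$, the decomposition group $H_w \subset H$ is infinite.
So for large $n$, the module $M_E \oplus \bigoplus_{w \mid S} \F_p[[H/H_w]]$ has Krull dimension at most $\rank_{\Z_p} H - 1$.
Lemma \ref{lem:slice} then gives a $\Z_p$-extension $N/E$ such that $h(N) < \infty$ and $N$ has only finitely many primes above $S$.

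Let $V_j \subset V$ correspond to the $j$-th layer of $N/E$.
By \eqref{eq:H1}, the numbers $\dim H^1(V_j) - p^j n/2$ are bounded above.
The global Euler characteristic formula (see \cite[Chaps.~VIII and X]{NSW08}) reads
\[
1 - \dim H^1(V_j) + \dim H^2(V_j) = - p^j n/2.
\]
Hence $\dim H^2(V_j)$ is bounded.
So for $U = \Gal(F_S/N)$, the group $H^2(U) = \varinjlim_j H^2(V_j)$ is finite.

Put $\Gamma = V/U \simeq \Z_p$.
By the Hochschild--Serre spectral sequence, $H^2(U)_{\Gamma} \simeq H^1(\Gamma, H^2(U))$ embeds in $H^3(V) = 0$.
As $H^2(U)$ is finite, this forces $H^2(U) = 0$.
Therefore $U$ is a free pro-$p$ group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
The field $F^{\cyc}$ has finitely many primes above $S$, tame inertia groups are pro-cyclic, and $X(F^{\cyc})/p$ is finite by assumption.
So only finitely many classes in $H^1(F_S/F^{\cyc})$ are locally trivial above $p$, and \eqref{eq:seq} shows $h(F^{\cyc}) < \infty$.

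Take $E$ as in Theorem \ref{thm:codim}(2) for $d = 2$, and put $H_1 = \Gal(\wtil{E}/E^{\cyc})$.
By Lemma \ref{lem:growth}(1) we have $h(E^{\cyc}) < \infty$, so $M_E$ is finitely generated over $\F_p[[H_1]]$.
Its Krull dimension is at most $\rank_{\Z_p} H_1 - 1$.
Lemma \ref{lem:slice} for $H_1$ gives a $\Z_p$-extension $N/E^{\cyc}$ with $h(N) < \infty$.

Choose a finite extension $F''$ of $F$ in $N$ such that $K = F'' F^{\cyc}$ satisfies
\[
[K:F^{\cyc}] > \max \{ 2h(N) + 1, \ g h(N) \}.
\]
Note that $h(K) \leq h(N)$.
Let $L \supset F''$ be strongly admissible, and let $M$ be $X(L)$ or $Y(D/L)$.
By Proposition \ref{prop:control}, $M$ is finitely generated over $\Z_p[[\Gal(L/K)]]$, of rank less than $[K:F^{\cyc}]$.
This rank equals $[K:F^{\cyc}]$ times the rank of $M$ over the domain $\Z_p[[\Gal(L/F^{\cyc})]]$.
The latter is an integer, so it is zero.
By Lemma \ref{lem:PN}(1), $M$ is pseudo-null.
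\end{proof}

\subsection{The work of Hachimori--Sharifi and Kataoka}\label{ss:compare}

Let $p$ be odd, and suppose that $L/F$ is a $p$-adic Lie extension of CM-fields with $F^{\cyc} \subset L \subset F_S$.
By Kataoka \cite[Theorem 1.2]{Kat24}, the module $X(L)^-$ can be pseudo-null only if the invariants of $X(F^{\cyc})^-$ satisfy $\mu^- = 0$ and $\lambda^- \leq 1$.
So enlarging $L$ among CM-fields does not help in general.
This is consistent with Theorem \ref{thm:main}.
The fields $L$ there contain all $\Z_p$-extensions of $\Q(\mu_p)$, so complex conjugation is not central and $L$ is never a CM-field.
The same fact was used in Step 1 of the proof of Proposition \ref{prop:trans}.

The largeness conditions in our theorems cannot be omitted.
Indeed, Hachimori--Sharifi \cite[\S 1]{HS05} give strongly admissible extensions of $\Q(\mu_{157})$, unramified outside $p = 157$, for which $X(L)$ is not pseudo-null.
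They asked for a natural class of extensions over which pseudo-nullity does hold, and Theorems \ref{thm:main} and \ref{thm:adm} provide such classes.
In particular, any $p$-adic Lie extension $L/F$ in $F_S$ is contained in another one in $F_S$, namely $L \wtil{F'}$, whose unramified Iwasawa module is pseudo-null.

Finally, the passage from one good extension to larger ones in \S \ref{ss:pf_main} is in the spirit of the going-up theorems of Marshall \cite{Mar01} and Lim \cite{Lim15}.
Those theorems need a good extension to start from, and Theorem \ref{thm:codim} shows that $F_S$ always contains one.

\end{document}
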